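\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\pr}{\partial}
\newcommand{\nab}{\nabla}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ze}{\zeta}
\newcommand{\Si}{\Sigma}
\newcommand{\MM}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\KK}{\mathcal K}
\newcommand{\af}{\mathfrak a}
\newcommand{\RR}{\mathbb R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{A Serrin-type breakdown criterion in General Relativity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a constant mean curvature foliation of an Einstein vacuum space-time can be continued as long as its leaves do not collapse and its second fundamental form lies in $L^p$ of space-time, for a fixed finite $p$. Nothing is assumed about the lapse, the curvature or the size of the data. This hypothesis gives no control along causal curves, so the Bel--Robinson energy inequality does not close. We replace it by a microlocal energy estimate based on the polarization of gravitational waves.
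\end{abstract}
\maketitle

\section{Introduction}

Let $(\MM_*,\mathbf g)$, with $\MM_*=\bigcup_{t\in[t_0,t_*)}\Si_t$, be a smooth, globally hyperbolic solution of the vacuum Einstein equations in $3+1$ dimensions. We ask what must go wrong at $t_*$ if the solution cannot be continued. Write $\mathbf T$ for the future unit normal of the leaves, $g$ for their metric, $n$ for the lapse and $k=-\frac12\mathcal L_{\mathbf T}g$ for the second fundamental form. As in \cite{KR}, the leaves are compact, connected, oriented and of Yamabe type $-1$, and they form a constant mean curvature (CMC) foliation:
\[
\tr k=t,\qquad t_*<0 .
\]
We make two assumptions, in which $\KK$ is an arbitrary finite constant.

\medskip
\noindent{\bf A1.} Every geodesic ball of radius $r\le1$ in a leaf has volume at least $r^3/\KK$.

\smallskip
\noindent{\bf A2.} $\displaystyle\int_{t_0}^{t_*}\!\int_{\Si_t}|k|^p\,dv_g\,dt\le \KK$.

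\begin{theorem}[Main theorem]\label{main}
There is an absolute constant $p<\infty$ such that, under {\bf A1} and {\bf A2}, the space-time and its CMC foliation extend smoothly beyond $t_*$.
\end{theorem}

The leaves have bounded volume, so {\bf A2} holds whenever $k\in L^q_tL^r_x$ with $q,r\ge p$. This is the form of the Serrin conditions for the Navier--Stokes equations. The assumption allows $|k|$ to grow like a small negative power of the distance to a causal curve, or to a null hypersurface. The theorem shows that no such singularity forms unless the leaves collapse.

We compare Theorem \ref{main} with three groups of earlier results.

{\bf 1.} Anderson \cite{An3} proved continuation when the space-time curvature is bounded. Klainerman and Rodnianski \cite[Theorem 1.1]{KR} proved it when
\begin{equation}\label{KR}
\sup_{t<t_*}\big(\|k(t)\|_{L^\infty}+\|\nab\log n(t)\|_{L^\infty}\big)<\infty ,
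\end{equation}
and asked whether the lapse term can be dropped. Wang \cite{W} replaced the supremum in $t$ by an integral. See also \cite{Par,Shao}. These criteria, like that of Beale, Kato and Majda \cite{BKM}, bound a supremum norm in space, which is what Gronwall's lemma needs in the energy inequality. A bound on $k$ alone implies {\bf A1} and {\bf A2}, so Theorem \ref{main} contains the criterion \eqref{KR}, with or without the lapse term. Its main point is that the supremum norm is not needed at all.

{\bf 2.} The bounded $L^2$ curvature theorem of Klainerman, Rodnianski and Szeftel \cite{KRS} also allows $k$ to be unbounded, and also assumes a lower bound on volumes of balls. It requires two derivatives of the metric. Condition {\bf A2} involves only one.

{\bf 3.} The closest result in spirit is due to Ai, Ifrim and Tataru \cite{AIT}. They used the null condition to obtain a continuation criterion below Lipschitz regularity for the time-like minimal surface equation. We do not know of an earlier criterion of this kind for the Einstein equations.

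\medskip
The proof has four steps.

{\bf 1.} \emph{Geometry of the leaves.} We bound their harmonic radius from below by a blow-up argument, in the manner of \cite{An1,Se}. The limit is a complete static solution, hence flat. This gives charts with $\pr g\in L^p$.

{\bf 2.} \emph{Blue shift.} The force on a light ray is of size $|\pr g|$, and {\bf A2} does not bound its integral along the ray. However, gravitational waves that cross the ray average out, and waves that travel with it are transverse and exert no force. We deduce that the blue shift is bounded. The use of the vacuum equations to improve the null geometry of a frequency-truncated metric goes back to \cite{KR2}. Our argument resembles averaging along irregular curves \cite{CG}.

{\bf 3.} \emph{A multiplier.} From this bound we build a Lyapunov function on phase space by means of pseudo-orbits, following an idea of Conley \cite{Co}. Its quantization replaces the Bel--Robinson energy in a positive commutator argument.

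{\bf 4.} \emph{Comparable frequencies.} Three waves of nearly equal frequency are either non-resonant, and removed by a normal form as in \cite{Sh}, or parallel. Parallel waves do not interact, because a quarter turn about their direction changes the sign of each of the three.

\medskip
The exponent $p$ given by the proof is effective but very large, far from the scale-invariant value $4$. The theorem therefore does not imply the results of \cite{W} or \cite{KRS}. We do not know whether {\bf A1} can be removed. We use the criterion \eqref{KR} at the very end, after proving that it holds.

\section{Constant mean curvature foliations}

\subsection{Equations}
We write $\tau=\tr k$, since we shall rescale and reparametrize. In coordinates $(t,x)$ with shift $\beta$, put $D_t=n\mathbf T=\pr_t-\beta^l\pr_l$. Then
\begin{gather}
D_tg_{ij}=-2nk_{ij}+g_{lj}\pr_i\beta^l+g_{il}\pr_j\beta^l,\label{eg}\\
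D_tk_{ij}=-\nab_i\nab_jn+n(R_{ij}+\tau k_{ij}-2k_{il}k^l_j)+k_{lj}\pr_i\beta^l+k_{il}\pr_j\beta^l,\label{ek}\\
R=|k|^2-\tau^2,\qquad \nab^jk_{ij}=0,\qquad \Delta n=|k|^2n-\dot\tau .\label{ec}
\end{gather}
The maximum principle gives $n\le 3/t^2$. The symbol $\pr$ denotes spatial derivatives, $e$ the Euclidean metric and $B_r$ a Euclidean ball. We abbreviate
\[
u=(\pr g,k),\qquad v=(\pr n,\pr\beta).
\]
In harmonic coordinates on a leaf, with $w=\log\det g$, we have
\begin{gather}
g^{ab}\pr_ag_{bc}=\tfrac12\pr_cw,\qquad \Delta=g^{ab}\pr_a\pr_b,\qquad R_{ij}=-\tfrac12\Delta g_{ij}+O(|\pr g|^2),\label{eh}\\
R=-\tfrac12\Delta w-\tfrac14|\pr g|_g^2+\tfrac12X,\qquad X=g^{aa'}g^{bb'}g^{cc'}\pr_ag_{bc}\,\pr_{b'}g_{a'c'}.\label{eR}
\end{gather}
The last identity follows from Bochner's formula for the coordinate functions. If $y$ is harmonic on every leaf and $\dot y=n\mathbf Ty$, then
\begin{equation}\label{eb}
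\begin{split}
\Delta\dot y&=-\nab_a\big((2nk^{ab}-n\tau g^{ab})\nab_by\big)\\
&=-2nk^{ab}\nab_a\nab_by-(2k^{ab}-\tau g^{ab})\nab_an\nab_by .
\end{split}
\end{equation}
When three such functions serve as coordinates, the shift is $\beta=-\dot y$.

We take $p$ large, and then $\ep>0$ small depending on $p$. The \emph{harmonic radius} $r_h$ at a point of a leaf is the supremum of those $r$ for which there is a harmonic chart $B_r$, centered at the point, with $|g-e|+r^{1/2}[g]_{C^{1/2}}\le\ep$. It is bounded below on compact subsets of $\MM_*$.

\subsection{Estimates on a fixed leaf}
The first lemma is a local form of the small-data positive mass argument in \cite{Ba}.

\begin{lemma}\label{cacc}
In a harmonic chart with $|g-e|\le2\ep$, every ball $B_{2r}$ satisfies
\[
\int_{B_r}|u|^2\les r\,\osc_{B_{2r}}g+\tau^2r^3 .
\]
\end{lemma}
\begin{proof}
Let $\phi$ be a cutoff for $B_r\subset B_{2r}$ and let $\omega=\osc_{B_{2r}}g$. Subtract a constant from $g$, integrate by parts twice and use \eqref{eh}. This gives
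\[
\int\phi^2X\,dx=\tfrac14\int\phi^2|\nab w|^2dx+O\big(\ep\|\phi\pr g\|_2^2+\omega r^{1/2}\|\phi\pr g\|_2\big).
\]
With the same error we may replace $dx$ by $e^{-w/4}dv_g$. Now integrate \eqref{eR} against $\phi^2e^{-w/4}dv_g$, using $R=|k|^2-\tau^2$ and
\[
e^{-w/4}\big(-\tfrac12\Delta w+\tfrac18|\nab w|^2\big)=2\Delta e^{-w/4}.
\]
Since $\Delta\phi^2=O(r^{-2})$, we have $\int\phi^2\Delta e^{-w/4}dv_g=O(r\omega)$. The errors are absorbed.
\end{proof}

Until the end of Section \ref{sLp} we assume the following.

\medskip
\noindent{\bf H.} $J\subset[t_0,t_*)$ is an interval of length $\rho^{1/2}$, containing its left endpoint $t_1$, and $r_h>10\rho$ on the leaves $\Si_t$, $t\in J$.
\medskip

Here $\rho$ is small depending on $\ep,\KK,t_0,t_*$. We replace $\mathbf g$ by $\rho^{-2}\mathbf g$ and keep $t$. Then $\dot\tau=\rho$, $\tau^2\le\ep$ and $n\le3/(t_*^2\rho)$. Let $\kappa(t)$ be the norm $\|k(t)\|_{L^p}$ after rescaling; it is $\rho^{1-3/p}$ times the original norm. Lemma \ref{cacc} and H\"older's inequality give, for $r\le1$,
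\begin{equation}\label{morrey}
\int_{B_r}|u|^2\les\ep r^{3/2},\qquad \int_{B_r}|k|^2\les\kappa^2r^{3-6/p}.
\end{equation}
We shall use a standard consequence of the Green function bounds for H\"older coefficients. Suppose $\int_{B_r}|\Delta f|\le Ar^\gamma$ on all balls. Then, in the interior, $C(A+\|f\|_{L^1})$ bounds $f$ in $C^{1/3}$ if $\gamma=\frac32$, and in $C^1$ if $\gamma=\frac94-\frac3p$.

\begin{lemma}\label{lapse}
We have $\rho/n\les\min(\ep,\kappa^2)$. On the unit ball about any point $x$,
\[
n\sim n(x),\quad \|n\|_{C^{1/3}}\les n(x),\quad |\pr n|\les(1+\kappa)n(x),\quad \int_{B_r}|\pr n|^2\les n(x)^2r^{3/2}.
\]
Moreover
\begin{equation}\label{times}
\int_J(\kappa+\kappa^p)\sup_{\Si_t} n\,dt\le\rho^{1/4},\qquad \int_J\inf_{\Si_t} n\,dt\ge\rho^{-1/4}.
\end{equation}
\end{lemma}
\begin{proof}
Take a chart centered where $n$ has its minimum $n_1$. Solve $\Delta f=|k|^2$ in $B_1$ with zero boundary values. By \eqref{morrey}, $-N\le f\le0$ with $N\les\min(\ep,\kappa^2)$. With $c=\rho/8$, the function $z=n_1+c(1-|x|^2)+(n_1+c)f$ satisfies $(-\Delta+|k|^2)z\le\rho$, and $z\le n$ on $\pr B_1$. Hence $z\le n$. At the center this says $c\le(n_1+c)N$, which is the first claim.

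Thus $\Delta n=Un$, where $U=|k|^2-\rho/n$ obeys
\[
\int_{B_r}|U|\les\min(\ep r^{3/2},\kappa r^{9/4-3/p}).
\]
Harnack's inequality for such potentials \cite{CFG} gives $n\sim n(x)$. The interior estimates above and Caccioppoli's inequality give the other local bounds.

By {\bf A2} and H\"older's inequality in $t$,
\[
\int_J\kappa\sup n\le C\rho^{\frac12-\frac7{2p}},\qquad \int_J\kappa^p\sup n\le C\rho^{p-4},\qquad \int_J\sup\frac1n\les\int_J\frac{\kappa^2}\rho\le C\rho^{\frac32-\frac7p}.
\]
These and the Cauchy--Schwarz inequality yield \eqref{times}.
\end{proof}

\subsection{Coordinates}
We call the integral curves of $\mathbf T$ normal curves, and use them to identify the leaves.

\begin{proposition}\label{charts}
Near each normal curve there are smooth coordinates $(t,y)\in J\times B_{1/2}$, harmonic on each leaf, in which the curve starts at $y=0$. With $n_0(t)=n(t,0)$ they satisfy
\begin{gather*}
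|g-e|\le2\ep,\qquad \|g(t)\|_{C^{1/2}}\les1,\qquad |g(t,y)-g(t_1,y)|\les\rho^{1/16},\\
|\beta|\les\ep^{1/2}n_0,\qquad \|\beta(t)\|_{C^1}\les\kappa n_0 .
\end{gather*}
In particular normal curves move by $O(\rho^{1/4})$ in these coordinates. The transported metrics $g(t)$, $t\in J$, differ from one another by $O(\rho^{1/16})$.
\end{proposition}
\begin{proof}
Make the bootstrap assumption that the transported metrics satisfy $|g(t)-g(t_1)|\le\ep'$ everywhere, where $\ep'$ is a small constant depending on $\ep$. Let $z$ be a harmonic chart of $g(t_1)$ given by {\bf H}, transported along normal curves. Solve $\Delta_{g(t)}y=0$ in $\{|z|<1\}$, with $y=z$ on the boundary. Then $y=z$ at $t_1$, and $\|y-z\|_{H^1}\les\ep'$.

On $\{|z|<\frac34\}$, Schauder estimates bound $y$ in $C^2$ relative to the charts of $g(t)$ given by {\bf H}. Hence $\langle\nab y^i,\nab y^j\rangle$ is bounded in $C^{1/2}$. It is within $O(\ep')$ of its initial value in $L^1$, hence within $O(\ep'^{1/7})$ uniformly. So $y$ is injective on balls of a fixed size. As $y$ is also uniformly close to $z$, it is a chart onto a set containing $B_{1/2}$, and the first two bounds hold.

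In the coordinates $z$ the coefficients of $\Delta$ are within $O(\ep)$ of constants. The Dirichlet problem in divergence form is therefore solvable in $W^{1,4}$ and in $W^{1,4/3}$. Thus $\|\nab y\|_{L^4}\les1$, and the first form of \eqref{eb} gives
\[
\|\dot y\|_{L^1}\les n_0\|k\|_{L^2(|z|<1)}\les n_0\min(\ep^{1/2},\kappa).
\]
In the interior, $\int_{B_r}|\nab^2y|^2\les r^{3/2}$ by \eqref{morrey}. The second form of \eqref{eb} and Lemma \ref{lapse} then give
\[
\int_{B_r}|\Delta\dot y|\les n_0\min(\ep^{1/2}r^{3/2},\kappa r^{9/4-3/p}),
\]
and the bounds for $\beta$ follow.

By \eqref{eg} and Lemma \ref{cacc}, $\|\pr_tg\|_{L^2}\les\kappa n_0$ in the coordinates $y$. So $g(t)-g(t_1)$ is $O(\rho^{1/4})$ in $L^2$, by \eqref{times}. Interpolating with $C^{1/2}$, it is $O(\rho^{1/16})$ uniformly. The map $z\mapsto y$ is the flow of $-\beta$, which is within $O(\rho^{1/4})$ of the identity in $C^1$. The transported metric at $z=0$ therefore changes by $O(\rho^{1/16})$. The center was arbitrary, so the bootstrap closes.
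\end{proof}

\subsection{An $L^p$ estimate for the metric}\label{sLp}
In one of these charts define a new time $s$ by $ds=n_0\,dt$ and $s(t_1)=0$. By \eqref{times} its range has length at least $\rho^{-1/4}$. In the next proposition $n$ and $\beta$ refer to $(s,y)$.

\begin{proposition}\label{Lp}
There is $r_0=r_0(p)>0$ such that, on every cylinder $Q=[s_2-r_0,s_2]\times B_{r_0}$ with $s_2\ge1$ in the range of $s$,
\[
\|(\pr_sg,u,v)\|_{L^p(Q)}+\|\pr v\|_{L^{p/2}(Q)}\le C(p).
\]
\end{proposition}
\begin{proof}
We know that $k$ and $v$ are bounded in $L^p$, and that $|n-1|\les r_0^{1/3}$ on $B_{3r_0}$. Translate $s_2$ to $0$. Let $\chi$ be a cutoff supported in $(-3r_0,0]\times B_{3r_0}$ and equal to $1$ on the doubled cylinder. Put $f=\chi(g-e)$. By \eqref{eg}, \eqref{ek} and \eqref{eh},
\[
\Delta_ef=\pr_sF^0+\pr_aF^a+G,
\]
where $F$ and $G$ are supported with $\chi$, and
\[
|F|+|\pr_sf|\les(\ep^{1/2}+r_0^{1/3})|\chi\pr g|+Z,\qquad |G|\les(1+|u|)(|\chi\pr g|+Z).
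\]
Here $Z=C(r_0)(1+|k|+|v|)$ on the support of $\chi$, and $Z=0$ elsewhere.

For $s>0$ set $f(s)=4f(-2s)-3f(-s)$, and extend $F^a$ and $G$ in the same way. Set $F^0(s)=3F^0(-s)-2F^0(-2s)$. Both $f$ and $F^0$ are continuous across $s=0$. Hence, on $\RR^4$,
\[
(\pr_s^2+\Delta_e)f=\pr_s(\pr_sf+F^0)+\pr_aF^a+G .
\]
The Calder\'on--Zygmund inequality bounds $\|\pr f\|_p$ by the $L^p$ norms of $\pr_sf$, $F$ and $|(s,y)|^{-3}*|G|$.

By Lemma \ref{cacc}, the mean of $|u|^2$ over a ball of radius $r$ in $\RR^4$ is $O(r^{-3/2})$. Let $h$ be supported with $\chi$, and let $\mathsf M$ be the maximal operator. A dyadic decomposition of the kernel and the Cauchy--Schwarz inequality give
\[
|(s,y)|^{-3}*\big((1+|u|)|h|\big)\les r_0^{1/4}(\mathsf M|h|^2)^{1/2}.
\]
The same holds for the reflected terms. Therefore
\[
\|\chi\pr g\|_p\le C(p)(\ep^{1/2}+r_0^{1/4})\|\chi\pr g\|_p+C(p,r_0),
\]
and we absorb the first term. The bound for $\pr v$ follows from $W^{2,p/2}$ estimates on each leaf for \eqref{ec} and \eqref{eb}.
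\end{proof}

\subsection{The harmonic radius}
We use the following theorem of Anderson \cite[Theorem 3.2]{An2}. A complete Riemannian $3$-manifold carrying a function $\bar n>0$ with $\nab^2\bar n=\bar n\,Ric$ and $\Delta\bar n=0$ is flat.

\begin{theorem}\label{radius}
Under {\bf A1} and {\bf A2}, $\inf_{\MM_*}r_h>0$.
\end{theorem}
\begin{proof}
Otherwise there are $t_j\to t_*$, $x_j\in\Si_{t_j}$ and $\rho_j\to0$ such that $r_h>10\rho_j$ for $t\le t_j$, while $r_h(x_j)\le40\rho_j$. Rescale, and take $J=[t_j-\rho_j^{1/2},t_j]$. Since $W^{1,p}(Q)\subset C^{1-4/p}$, the leaf $\Si_{t_j}$ has harmonic charts of a fixed size about every point, with metric bounded in $C^{1-4/p}$. By \cite[Chapter 11]{Pe}, a subsequence of the leaves, pointed at $x_j$, converges in $C^{3/4}$ to a complete manifold $(N,g_\infty)$. The charts converge to harmonic charts of $N$.

Let $\sigma$ be the reparametrization of $t$ by proper time along the normal curve through $x_j$, with $\sigma(t_j)=0$. Let $n_j$ be its lapse. By Lemma \ref{lapse}, $n_j$ is bounded above and below in any chart at bounded distance from $x_j$. So the bounds of Proposition \ref{Lp} hold there for $-1\le\sigma\le0$. In addition $k_j\to0$ in $L^p$, $\Delta n_j\to0$ in $L^{p/2}$, and $g_j(\sigma,y)\to g_\infty(y)$ uniformly.

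We claim that $\pr g_j\to\pr g_\infty$ in $L^2_{\rm loc}$. Equation \eqref{ek} has the form
\[
n_jg_j^{ab}\pr_a\pr_bg_j=\dv_{\sigma,y}F_j+G_j,
\]
with $F_j\to0$ in $L^2$ and $G_j$ bounded in $L^1$. Testing with $\phi\,(g_j-g_\infty)$, where $\phi\ge0$ is a cutoff, gives
\[
\int\phi\,n_jg_j^{ab}\pr_ag_j\cdot\pr_b(g_j-g_\infty)\to0 .
\]
The same limit holds with $\pr_ag_\infty$ in place of $\pr_ag_j$: approximate it in $L^2$ by a smooth function and integrate by parts. Subtracting proves the claim.

Fix a nonzero $\psi\ge0$ in $C_c^\infty(-1,0)$. The averages $\int\psi n_j\,d\sigma$ along normal curves subconverge, locally uniformly, to a function $\bar n>0$ on $N$. In each chart the averages at fixed $y$ have the same limit, and converge weakly in $W^{1,p}$. Integrate \eqref{ek} and the lapse equation against $\psi$. By the claim we can pass to the limit, and we obtain $\nab^2\bar n=\bar n\,Ric$ and $\Delta\bar n=0$ weakly.

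In harmonic coordinates this is an elliptic system for $(g_\infty,\bar n)\in W^{1,p}$, so the solution is smooth. Hence $N$ is flat. By {\bf A1} it has cubic volume growth, so $N=\RR^3$. Solving Dirichlet problems on large balls and using Schauder estimates, we find that the rescaled harmonic radius at $x_j$ tends to infinity. This is a contradiction.
\end{proof}

\section{Basic estimates in harmonic charts}

\subsection{Low norms}
Put
\[
\de=4/p,\qquad \eta=7\de .
\]
By Theorem \ref{radius}, {\bf H} holds with a fixed small $\rho$ and $J=[t_*-\rho^{1/2},t_*)$. The lapse is then bounded above and below. Rescale once more and increase $t_1$. We obtain finitely many charts $(t,x)\in[t_1,t_*)\times B_{10}$, harmonic on the leaves, whose balls $B_{1/2}$ cover every leaf. On each leaf the transition maps are harmonic, hence bounded in $C^2$ in the interior.

Let $\af(t)=1+\max\|u(t)\|_{L^p(B_1)}$, the maximum being over the charts. On $B_9$, Section 2 gives
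\begin{equation}\label{low}
\begin{gathered}
|g-e|\le2\ep,\quad n\sim1,\quad |\beta|\les1,\quad \|g\|_{C^{1-\de}_{t,x}}+\|u(t)\|_{L^2}+\|\af\|_{L^p_t}\les1,\\
\|u(t)\|_{L^p}+\|v(t)\|_{L^\infty}\les\af,\qquad \|v(t)\|_{W^{1,p/2}}+\|\pr w(t)\|_{W^{1,p/2}}\les\af^2 .
\end{gathered}
\end{equation}
The bound for $w$ comes from \eqref{eR}. From now on constants may depend on $p$ and on the constants in \eqref{low}.

We work in one chart. Multiply $g-e$, $n-1$, $\beta$, $k$ and the curvature by a cutoff equal to $1$ on $B_7$ and supported in $B_8$, keeping the same notation. Let $f_\mu=P_\mu f$, $\mu=1,2,4,\dots$, be the Littlewood--Paley pieces in $x$. The equations hold on $B_7$. We use them on $B_6$, after applying operators whose kernels decay rapidly at a scale $\mu^{-1}$ or $\la^{-1/2}$. The exterior of $B_7$ then contributes errors that are smaller than any power of the frequency, and we omit them.

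\begin{lemma}\label{sup}
For all $t$ and $\mu$, $\|u_\mu(t)\|_\infty\les\mu^\de$.
\end{lemma}
\begin{proof}
For $\pr g$ this follows from the H\"older bound. By \eqref{ek}, \eqref{low} and Bernstein's inequality,
\[
\|k_\mu\|_\infty\les\mu^{3/p}\af,\qquad \|\pr_tk_\mu\|_\infty\les\mu^{1+3/p}\af+\mu^{6/p}\af^2 .
\]
Average the first bound, and integrate the second, over a time interval of length $\sim\mu^{-1}$ containing $t$.
\end{proof}

\subsection{Frozen coefficients}
Given $(t',x')$ with $x'\in B_5$, let $g_0=g(t',x')$, $n_0(t)=n(t,x')$ and $\beta_0(t)=\beta(t,x')$. The \emph{frozen coordinates} at this point are
\[
s=\int_{t'}^tn_0,\qquad y=g_0^{1/2}\Big(x-x'+\int_{t'}^t\beta_0\Big).
\]
Thus $n_0\pr_s=\pr_t-\beta_0\cdot\pr_x$. We do not freeze $n$ and $\beta$ in time, because we have no control of their time derivatives.

\begin{lemma}\label{frozen}
Let $d=\mu^{-1}+|t-t'|+|x-x'|$. In frozen coordinates, with Euclidean operators, each of
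\begin{gather*}
\mu(\pr_sg_\mu+2k_\mu),\qquad \pr(\pr_sg_\mu+2k_\mu),\qquad \pr_sk_\mu+\tfrac12\Delta g_\mu,\\
\mu\dv g_\mu,\qquad \mu\,\pr\tr g_\mu,\qquad \dv k_\mu,\qquad \mu\tr k_\mu
\end{gather*}
is $O(\af^2\mu^{1+2\de}d^{1-\de})$.
\end{lemma}
\begin{proof}
The coefficients $g,n,\beta$ differ from their frozen values by $O(\af d^{1-\de})$. Write \eqref{ek} as
\begin{multline*}
(\pr_t-\beta_0\cdot\pr)k+\tfrac12n_0g_0^{ab}\pr_a\pr_bg\\
=\pr_a\big[(\beta^a-\beta_0^a)k-\tfrac12(ng^{ab}-n_0g_0^{ab})\pr_bg\big]+O(|u|^2+|u||v|+|\pr v|).
\end{multline*}
Apply $P_\mu$, and use H\"older's inequality against its kernel. The first term on the right contributes $O(\af^2\mu^{1+3/p}d^{1-\de})$ and the second $O(\af^2\mu^{6/p})$. This bounds the third expression. The others follow in the same way from \eqref{eg}, from $\nab^jk_{ij}=0$ and $\tr_gk=\tau(t)$, and from
\[
2g^{ab}\pr_ag_{bc}=g^{ab}\pr_cg_{ab}=\pr_cw .
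\]
Here we use that $g\,\pr\beta$ and $\pr w$ are $O(\af^2)$ in $W^{1,p/2}$.
\end{proof}

\subsection{High norms}
Fix $t_2<t_*$ and set
\[
M=2+\sup_{t_1\le t\le t_2}\max\|u(t)\|_{H^2(B_1)},
\]
where the maximum is over the charts. This is finite. Our goal is to bound it independently of $t_2$, so we may assume that it is large.

First, $\|u\|_{H^2(B_9)}\les M$. Indeed, a transition map $\Phi$ is bounded in $C^2$ and solves $g^{ab}\pr_a\pr_b\Phi=0$ in a chart where $u$ is controlled. Differentiating this equation gives, locally,
\[
\|\pr^3\Phi\|_4\les1+\|u\|_4,\qquad \|\pr^4\Phi\|_2\les1+\|u\|_{H^1}+\|u\|_4^2 .
\]
Interpolation with $L^2$ gives $\|u\|_{H^1}+\|u\|_4^2\les M^{3/4}$, and the chain rule proves the claim.

By Lemma \ref{sup} it follows that
\[
\|u\|_\infty\les\sum_\mu\min(\mu^\de,\mu^{-1/2}M)\les M^{2\de}.
\]
From now on we fix a dyadic frequency
\[
\la\ge M^{2/5}.
\]
We write $A\lea B$ for $A\les\la^{C\eta}B$ with $C$ an absolute constant, independent of $p$. The remaining condition on $p$ is that $\eta$ be small compared with finitely many such constants. Implicit constants never depend on $\la$, $M$ or $t_2$.

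Let $W=E+iH$, where $E=Ric+\tau k-k^2$ and $H=\pm\operatorname{curl}k$ are the electric and magnetic parts of the space-time curvature. Moser's inequalities, and elliptic estimates for \eqref{ec} and \eqref{eb}, give
\begin{equation}\label{high}
\|u\|_{H^2}+\|W\|_{H^1}\les M,\quad \|u\|_\infty+\af\les\la^\eta,\quad \|v\|_{C^{1/2}}\lea1,\quad \|v\|_{H^3}\lea M .
\end{equation}

\subsection{The Bianchi equations and polarization}
With a suitable sign for $H$, the Bianchi equations \cite[Chapter 7]{CK} read
\begin{equation}\label{bianchi}
D_tW=n\,\mathcal C(g)\pr W+n\,\mathcal B(g)[u]W+\mathcal B_1(g)[v]W,
\end{equation}
where $(\mathcal C(g)\pr W)_{ij}=-i\in_{(i}{}^{ab}\pr_aW_{j)b}$. In addition,
\begin{equation}\label{divW}
g^{ab}\pr_aW_{bc}\quad\text{and}\quad g^{ab}\pr_cW_{ab}\quad\text{are bilinear in }(u,W).
\end{equation}
We need only two facts about $\mathcal B$ and $\mathcal B_1$. They are complex linear in $W$, because the equations are invariant under duality. They are also covariant, being contractions with $g$, $g^{-1}$ and the volume form.

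The bilinear terms in \eqref{bianchi} and \eqref{divW} have $H^1$ norm $\lea M$. Recall that $\|[P_\nu,c]f\|_2\les\nu^{-1}\|\pr c\|_\infty\|f\|_2$. Hence, for $\nu\gtrsim\la^{1-10\eta}$,
\begin{equation}\label{Wnu}
\|D_tW_\nu-n\,\mathcal C(g)\pr W_\nu\|+\|g^{ab}\pr_a(W_\nu)_{bc}\|+\|g^{ab}\pr(W_\nu)_{ab}\|\lea M/\la
\end{equation}
in $L^2(B_6)$.

The operator $\mathcal C(g)\pr$ has symbol $-iC(g,\xi)$. The matrix $2C/|\xi|_g$ is the self-adjoint generator of rotations about $\xi$ acting on symmetric tensors. Its eigenvalues $0,\pm1,\pm2$ are the \emph{helicities}. Let $\Pi_\pm(g,\xi)$ be the rank one projections onto helicity $\pm2$. Then $\Pi=\Pi_++\Pi_-$ projects onto the transverse traceless (TT) tensors.

In any space of tensors, let $\PP(\xi)=\PP(-\xi)$ be the $(-1)$-eigenspace of the rotation through $\pi/2$ about $\xi$. It contains the TT tensors and their products with $\xi$. We use two selection rules.
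\begin{itemize}
\item[(P1)] A scalar or covector valued linear map that is equivariant under rotations about $\xi$ vanishes on $\PP(\xi)$.
\item[(P2)] Suppose an operator or Hermitian form on symmetric tensors depends linearly and equivariantly on tensors of rank at most three. Then its entries between helicities $2$ and $-2$ vanish.
\end{itemize}
The first holds because a quarter turn has no eigenvalue $-1$ on scalars or covectors. The second holds because tensors of rank at most three have no component of helicity $\pm4$.

\subsection{The truncated system}
Choose a dyadic $\mu_0\sim\la^{1-10\eta}$. Write $f^\flat=\sum_{\mu\le\mu_0}f_\mu$ and $f^\sharp=f-f^\flat$. Replace $g,n,\beta,u,v$ in \eqref{bianchi} by their $\flat$ parts, and call the resulting error $F$. In Weyl quantization,
\begin{equation}\label{trunc}
\pr_tW+iA^wW=B^wW+F,\qquad A=n^\flat C(g^\flat,\xi)-\beta^\flat\cdot\xi .
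\end{equation}
The matrix $B(t,x)$ is a covariant linear expression in $n^\flat u^\flat$ and $v^\flat$.

Fix a sign. On the range of $\Pi_\pm=\Pi_\pm(g^\flat,\xi)$, the matrix $A$ has the eigenvalue
\[
a=\pm n^\flat|\xi|_{g^\flat}-\beta^\flat\cdot\xi .
\]
Let $\Theta$ be the matrix of the Hermitian form $|\Pi_\pm W|^2_{g^\flat}$. We write $\{f,h\}=\pr_\xi f\,\pr_xh-\pr_xf\,\pr_\xi h$ and $\re Z=\frac12(Z+Z^*)$.

\begin{lemma}\label{algebra}
For a real function $m(t,x,\xi)$ put $q=m\Theta$ and
\[
G=\pr_tq-\re\{q,A\}+2\re(qB).
\]
Then, for $x\in B_5$,
\[
\Pi^*G\,\Pi=(\pr_tm+\{a,m\}+Vm)\Theta,\qquad V=n^\flat\ell(g^\flat,\xi)u^\flat+O(\af).
\]
Here $V$ is real and independent of $m$. The linear form $\ell$ is smooth, homogeneous of degree zero in $\xi$, and vanishes on $\PP(\xi)$.
\end{lemma}
\begin{proof}
Take the sign $+$. The terms containing derivatives of $m$ are
\[
\pr_tm\,\Theta+\re\big[\Theta(\pr_\xi A\,\pr_xm-\pr_xA\,\pr_\xi m)\big].
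\]
For a derivative $\pr'$ in any fixed direction of $(x,\xi)$, we have $\Pi_+(\pr'A)\Pi_+=(\pr'a)\Pi_+$. Also $\Pi_+(\pr'A)\Pi_-=0$, by (P2). These terms therefore contribute $(\pr_tm+\{a,m\})\Theta$.

The rest is $mG_0$, where $G_0=\pr_t\Theta-\re\{\Theta,A\}+2\re(\Theta B)$. In $G_0$ the undifferentiated shift appears only through $(\pr_t-\beta^\flat\cdot\pr)g^\flat$. By \eqref{eg} and the commutator bound $\mu_0^{-1}\|v\|_\infty\|u\|_\infty\les1$, this tensor equals $-2n^\flat k^\flat+O(\af)$. So $G_0$ depends linearly and covariantly on tensors of rank at most three, namely $n^\flat u^\flat$ and tensors of size $O(\af)$. Its $(+,-)$ entry vanishes by (P2).

For a derivative $\pr'$ with respect to $g$ or $\xi$, (P2) also gives
\[
(\pr'\Theta)\Pi_-=\Theta\,\Pi_+(\pr'\Pi_+)\Pi_-=0 .
\]
Hence the $(-,-)$ entry of $G_0$ vanishes too. Let $V$ be the $(+,+)$ entry. It is invariant under rotations about $\xi$, so (P1) applies.
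\end{proof}

\section{Null geodesics}

\subsection{Averages along a ray}
\begin{lemma}\label{ray}
Let $r=\mu^{-1+4\de}$ and $I=[t',t'+r]\subset[t_1,t_*)$. In the frozen coordinates at $(t',x')$, and for any unit vector $N$, the integral $\int_Iu_\mu(s,sN)\,ds$ lies within $O(r\mu^{-\de})$ of $\PP(N)$.
\end{lemma}
\begin{proof}
For $|y|\le r$ let $\bar g(y)=\int_Ig_\mu(s,sN+y)\,ds$, and define $\bar k$ likewise. The error in Lemma \ref{frozen} has integral $O(\mu^{1+2\de}r^{2-2\de})=O(1)$ over $I$. Integrate the evolution equations along the ray, and bound the endpoint terms by Lemma \ref{sup}. We get
\[
\mu|\pr_N\bar g-2\bar k|+|\pr(\pr_N\bar g-2\bar k)|+|\pr_N\bar k-\tfrac12\Delta\bar g|\les\mu^\de .
\]
Hence the Laplacian in the directions orthogonal to $N$ satisfies $|\Delta_\perp\bar g|\les\mu^\de$. Also $|\bar g|\les r\mu^{\de-1}$. The interior gradient estimate on a disc of radius $(r/\mu)^{1/2}$ gives
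\[
|\pr_\perp\bar g(0)|\les\mu^\de(r/\mu)^{1/2}=r\mu^{-\de}.
\]
Finally, $\dv\bar g$ and $\pr\tr\bar g$ are $O(\mu^{-1})$. So, up to $O(r\mu^{-\de})$, the tensor $h=\pr_N\bar g(0)$ is TT and $(\pr\bar g,\bar k)(0)=(N\otimes h,\frac12h)$.
\end{proof}

\subsection{The blue shift}
Consider the Hamiltonian flow $\dot x=\pr_\xi a$, $\dot\xi=-\pr_xa$ in the variables $z=(x,\ze)$, where $\ze=\xi/\la$. Its orbits are the null geodesics of the truncated metric. Let
\[
\Omega=\{|x|<5,\ \tfrac18\le|\ze|\le8\}.
\]
On $\Omega$ the vector field $Z$ of the flow, and the function $V$, satisfy
\begin{equation}\label{ZV}
|(Z,V)|+|\pr_\ze(Z,V)|+\mu_0^{-1}|\pr_x(Z,V)|\les\la^\eta .
\end{equation}
A \emph{pseudo-orbit} is a path that follows the flow except for finitely many jumps. Let $c(I)$ be the total Euclidean length of its jumps during a time interval $I$.

\begin{proposition}\label{blue}
If $t_*-t_1$ is small enough, independently of $\la$ and $M$, then every pseudo-orbit in $\Omega$ satisfies, on every interval $I$,
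\[
\osc_I\ze+\Big|\int_IV\,dt\Big|\les\varpi(I):=|I|^{1/2}+\la^{6\de}c(I).
\]
\end{proposition}
\begin{proof}
Both $V$ and $\dot\ze$ have the form $n^\flat\ell(g^\flat,\ze)u^\flat+O(\af)$, with $\ell$ vanishing on $\PP(\ze)$. For $\dot\ze$ this follows from (P1), since $\ell u$ is a multiple of $\pr g_{ij}\ze^i\ze^j$. The terms $O(\af)$ contribute $O(|I|^{1/2})$. It remains to estimate $\int_In^\flat\ell\,u_\mu\,dt$ for each $\mu\le\mu_0$.

Let $K$ be the least constant such that $\osc_I\ze\le K\varpi(I)$ for all $I$. It is finite by \eqref{ZV}. Cut $I$ into windows $I'$ of length $r=\mu^{-1+4\de}$ and one shorter interval. By Lemma \ref{sup}, the shorter interval contributes $O(|I|^{1/2}r^{1/2}\mu^\de)$.

On a window, freeze the coefficients and $\ze$ at the starting point. Compare $x(t)$ with the corresponding ray $\bar x(t)$ of Lemma \ref{ray}. By \eqref{low} and $\mu_0^{-1}\le r$, both $\sup_{I'}|x-\bar x|$ and the integral over $I'$ of the change in $n^\flat\ell$ are
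\[
O\big(r\osc_{I'}\ze+r^{3/2}+c(I')\big).
\]
We have $\mu^{-1}|\pr u_\mu|+|u_\mu|\les\mu^\de$, and $\mu^{1+\de}r=\mu^{5\de}$. Lemma \ref{ray} therefore gives
\[
\Big|\int_{I'}n^\flat\ell\,u_\mu\,dt\Big|\les r\mu^{-\de}+\mu^{5\de}\big(r\osc_{I'}\ze+c(I')\big).
\]
Now $\sum_{I'}r\,\varpi(I')\le r^{1/2}\varpi(I)$. So the windows together contribute
\[
O\big(|I|\mu^{-\de}+\mu^{5\de}c(I)+K\mu^{5\de}r^{1/2}\varpi(I)\big).
\]
Windows occur only when $r\le t_*-t_1$. Summing over $\mu$, we obtain
\[
\osc_I\ze+\Big|\int_IV\Big|\le C\big(1+K(t_*-t_1)^{1/4}\big)\varpi(I).
\]
Hence $K\le2C$ if $t_*-t_1$ is small.
\end{proof}

We increase $t_1$ accordingly. This does not affect \eqref{low} or Lemma \ref{sup}.

\subsection{A Lyapunov function}
Let $S$ be the class of symbols satisfying
\[
|\pr_x^\alpha\pr_\xi^\gamma b|\le C_{\alpha\gamma}\,\la^{(1-7\eta)|\alpha|-(1-3\eta)|\gamma|},
\]
with constants independent of $\la$, $M$ and $t$.

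\begin{proposition}\label{lyap}
For each $t_3\in[t_1,t_2]$ there is a function $m\ge0$, Lipschitz in $t\in[t_1,t_3]$ and supported in $\{|x|\le\frac92,\ \frac16\le|\ze|\le6\}$, such that
\begin{gather*}
m\in S,\qquad \pr_xm,\ \la\pr_\xi m\in\la^\eta S,\qquad \pr_tm\in\la^{2\eta}S,\\
\pr_tm+\{a,m\}+Vm\le C\la^{-\eta},\\
m(t_3,\cdot)\ge1\quad\text{on }\{|x|\le\tfrac52,\ \tfrac12\le|\ze|\le2\}.
\end{gather*}
\end{proposition}
\begin{proof}
Fix a cutoff $0\le m_*\le1$ that equals $1$ on $\{|x|\le3,\ \frac13\le|\ze|\le3\}$ and is supported in $\{|x|\le\frac72,\ \frac14\le|\ze|\le4\}$. Define
\[
m_0(t,z)=\sup_\gamma\ \exp\Big(\int_t^{t_3}V\Big)\big(m_*(\gamma(t_3))-\la^\eta c([t,t_3])\big)_+ .
\]
The supremum is over pseudo-orbits $\gamma$ starting from $z$ at time $t$, and jumps at the endpoints are allowed.

If $\gamma$ gives a positive value, its jumps total less than $\la^{-\eta}$. Since $\eta>6\de$, we may apply Proposition \ref{blue} backward from $t_3$, with a first exit argument. For $t_*-t_1$ small and $\la$ large, it shows that $\gamma$ stays in $\{|x|\le4,\ \frac15\le|\ze|\le5\}$ and that $|\int V|\les1$. So $m_0$ is bounded and supported in this set.

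Adding an initial jump shows that $m_0$ is $O(\la^\eta)$-Lipschitz in $z$. Next, an initial stretch of duration $h$ can be replaced by a single jump, or inserted and then undone by a jump. By \eqref{ZV}, either change raises the total jump length, and alters $\int V$, by at most $O(\la^\eta h)$. So $m_0$ is $O(\la^{2\eta})$-Lipschitz in $t$. Following the exact flow for a short time shows that
\[
(\pr_t+Z\cdot\pr_z+V)m_0\le0\quad\text{almost everywhere.}
\]

Let $m$ be the mollification of $m_0$ at scale $\la^{-1+7\eta}$ in $x$ and $\la^{-3\eta}$ in $\ze$. The symbol bounds follow, and so does the lower bound, since $m_0(t_3,\cdot)\ge m_*$. By \eqref{ZV}, $Z$ and $V$ oscillate by $O(\la^{-2\eta})$ on the support of the mollifier. As $|\pr_zm_0|\les\la^\eta$, the differential inequality survives with error $O(\la^{-\eta})$.
\end{proof}

\section{Curvature energy estimates}

We use the Weyl calculus for the class $S$, whose small parameter is $h=\la^{-4\eta}$; see \cite[\S\S18.5--18.6]{Ho}. Symbols in $S$ give bounded operators on $L^2$. The remainder in the expansion of a composition has the size of the first omitted term. A Hermitian matrix symbol $b\le0$ in $S$ satisfies the sharp G\aa rding inequality $b^w\le Ch$.

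Let $q=m\Theta$, with $m$ from Proposition \ref{lyap}. The next estimate is proved in Section \ref{sF}.

\begin{proposition}\label{Fest}
$\displaystyle\Big|\int_{t_1}^{t_3}\langle F,q^wW\rangle\,dt\Big|\les\la^{-\eta}(M/\la)^2$.
\end{proposition}

From here on constants may also depend on the smooth data on $\Si_{t_1}$.

\begin{theorem}\label{energy}
For $t_3\in[t_1,t_2]$ and $\la\ge M^{2/5}$,
\[
\|\pr W_\la(t_3)\|_{L^2(B_2)}\les\la^{-\eta/2}M .
\]
\end{theorem}
\begin{proof}
Let $\mathcal E_\pm(t)=\langle q^wW,W\rangle$, for the two choices of sign. The symbol $q$ is supported where $|\xi|\sim\la$. In all compositions with $q^w$ we may therefore localize $A$ and $B$ to $|\xi|\sim\la$, with negligible error. We may likewise replace $W$ by a sum $\tilde W$ of boundedly many $W_\nu$ with $\nu\sim\la$. Note that $\|\tilde W\|_2\les M/\la$.

We have
\[
\pr_\xi A\in S,\qquad \la^{-1}\pr_xA,\ B,\ \pr_xq,\ \la\pr_\xi q\in\la^\eta S .
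\]
Also $qA=A^*q=aq$, so the leading terms cancel when we differentiate $\mathcal E_\pm$ using \eqref{trunc}. The next terms form the symbol $G\in\la^{2\eta}S$ of Lemma \ref{algebra}. The remainders lie in $\la^{2\eta}hS=\la^{-2\eta}S$. Hence
\[
\dot{\mathcal E}_\pm=\langle G^w\tilde W,\tilde W\rangle+2\re\langle F,q^wW\rangle+O\big(\la^{-2\eta}(M/\la)^2\big).
\]

The range of $\Pi$ is the kernel of $W\mapsto(\xi^bW_{bc},\,\xi\tr W)$. So $1-\Pi$ is this map followed by a smooth symbol of degree $-1$. By \eqref{Wnu} and $\|g^\sharp\|_\infty\lea\la^{-1}$, every $b\in S$ supported with $m$ satisfies
\begin{equation}\label{TT}
\|(b(1-\Pi))^w\tilde W\|_2\les hM/\la .
\end{equation}
We may thus replace $G$ by $\Pi^*G\Pi$. Lemma \ref{algebra}, Proposition \ref{lyap} and the G\aa rding inequality give
\[
\langle G^w\tilde W,\tilde W\rangle\le C\la^{-\eta}(M/\la)^2 .
\]
The data at $t_1$ are smooth, so $\mathcal E_\pm(t_1)\les\la^{-4}$. With Proposition \ref{Fest} we conclude that
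\[
\mathcal E_\pm(t_3)\le C\la^{-\eta}(M/\la)^2 .
\]
At time $t_3$, the sum of the two symbols $q$ dominates a positive multiple of $\Pi^*\Pi$ on $\{|x|\le\frac52,\ \frac12\le|\ze|\le2\}$. The G\aa rding inequality and \eqref{TT} now give
\[
\la^{-2}\|\pr W_\la\|^2_{L^2(B_2)}\le C(\mathcal E_++\mathcal E_-)+Ch(M/\la)^2,
\]
which proves the theorem.
\end{proof}

\section{Proof of Main Theorem \ref{main}}

Differentiate the Gauss equation, written with \eqref{eh}, and take the divergence of the Codazzi equation. This gives
\[
g^{ab}\pr_a\pr_bu=\mathcal D(g)\pr(E,H)+O(|u||\pr u|+|u|^3),
\]
where $\mathcal D$ is smooth. The last term is polynomial in $u$ and $\pr u$, with coefficients depending on $g$, and has $H^1$ norm $\lea M$. Apply $P_\la$ and commute. Interior elliptic estimates and Theorem \ref{energy} yield
\[
\|u_\la(t)\|_{H^2(B_1)}\les\la^{-\eta/2}M\qquad\text{for }\la\ge M^{2/5},\ t\in[t_1,t_2].
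\]
By the $L^2$ bound in \eqref{low}, the frequencies below $M^{2/5}$ contribute $O(M^{4/5})$. Summing, and taking the supremum over $t$ and over the charts, we obtain
\[
M\les M^{4/5}+M^{1-\eta/5}.
\]
So $M$ is bounded independently of $t_2$. By Sobolev embedding $k$ and $\af$ are bounded up to $t_*$. By \eqref{low}, so is $\nab\log n$. Thus \eqref{KR} holds, and \cite[Theorem 1.1]{KR} extends the space-time and its foliation beyond $t_*$. \qed

\section{Estimates for $F$}\label{sF}

It remains to prove Proposition \ref{Fest}. Put $\phi=q^wW$. Up to negligible errors, $\phi$ is localized to $B_5$ and to frequencies $\sim\la$, and $\|\phi\|_2\les M/\la$.

\subsection{Reduction to comparable frequencies}
Taylor expansion in $g^\sharp$ gives $F=F_0+c_1\pr W+c_0W$, where
\begin{gather*}
F_0=n^\flat\,\mathcal C'(g^\flat)[g^\sharp]\pr W+n^\flat\,\mathcal B(g^\flat)[u^\sharp]W,\\
|c_1|\les|g^\sharp|^2+|n^\sharp|+|\beta^\sharp|,\qquad |c_0|\lea|g^\sharp|+|n^\sharp|+|v^\sharp| .
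\end{gather*}
By \eqref{high},
\[
\|c_1\|_\infty\lea\la^{-3/2},\qquad \|c_0\|_\infty\lea\la^{-1/2},\qquad \|c_0\|_2\lea\la^{-3}M .
\]
Moreover $\|W^\sharp\|_2\lea M/\la$. Since $W$ is a derivative of a term of size $|u|$ plus a term of size $|u|^2$, we also have $\|W^\flat\|_\infty\les\mu_0\la^\eta$. Hence $\|c_1\pr W+c_0W\|_2\lea\la^{-3/2}M$, which is acceptable.

Decompose $F_0$ into terms involving $g_\mu$ or $u_\mu$, with $\mu>\mu_0$, and $W_\nu$. The coefficients are smooth at scale $\mu_0^{-1}$, so they do not affect the following frequency analysis.

The part with $\nu\le\mu_0$ pairs with $\phi$ only when $\mu\sim\la$. Its $L^2$ norm is then at most a constant times
\[
\|g_\mu\|_2\|\pr W^\flat\|_\infty+\|u_\mu\|_2\|W^\flat\|_\infty\les\la^{-9\eta}M/\la .
\]
The remaining terms have $L^2$ norm $O\big(\la^\eta M/\min(\mu,\nu)\big)$. If $\max(\mu,\nu)>\la^{1+10\eta}$, they pair with $\phi$ only when $\mu\sim\nu$, and these terms sum to $O(\la^{-9\eta}M/\la)$.

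This leaves $O(\log^2\la)$ terms with
\begin{equation}\label{range}
\la^{1-10\eta}\les\mu,\nu\les\la^{1+10\eta}.
\end{equation}
H\"older's inequality bounds the pairing of each with $\phi$ by $C\la^{11\eta}(M/\la)^2$. It suffices to improve this, after integration in time, by the factor
\[
\theta=\la^{-13\eta}.
\]

\subsection{A trilinear estimate}
Call a tensor field $f(s,y)$ on $I\times\RR^3$ an \emph{approximate wave} of size $N(s)$ in $L^q$ if $f=f^++f^-+f^0$ with the following properties. The transforms $\widehat{f^\pm}(s,\xi)$ take values in $\PP(\xi)$, and are supported where $|\xi|$ is comparable to one frequency in the range \eqref{range}. For each $s$,
\[
\|f^\pm\|_q\les N,\qquad \|f^0\|_q+\la^{-1}\|(\pr_s\pm i|D|)f^\pm\|_q\lea\la^{-1/2}N .
\]
This class is preserved by complex conjugation.

\begin{lemma}\label{tri}
Let $\mathcal T$ be an $SO(3)$-invariant trilinear form of norm $O(1)$. Let $f_1$ be an approximate wave of size $1$ in $L^\infty$, and let $f_2,f_3$ be approximate waves of sizes $N_2,N_3$ in $L^2$. Then
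\[
\Big|\int_I\!\int\mathcal T(f_1,f_2,f_3)\,dy\,ds\Big|\les\theta\int_IN_2N_3\,ds+\la^{-3/4}\sum_{s\in\pr I}N_2N_3 .
\]
\end{lemma}
\begin{proof}
The parts $f_j^0$ are acceptable by H\"older's inequality. So we may assume $f_j=f_j^{\sigma_j}$ for some signs $\sigma_j$. Decompose $f_j=\sum_\omega f_j^\omega$ by smooth even Fourier cutoffs to double cones of aperture $\theta$ about lines $\omega$. On a dyadic annulus these cutoffs have kernels that are uniformly bounded in $L^1$.

First consider triples of lines within $O(\theta)$ of one line $\omega$. Let $\mathcal R_\xi$ be the quarter turn about $\xi$. Since $\mathcal R_\xi\widehat{f_j}(\xi)=-\widehat{f_j}(\xi)$, the operator $1+\mathcal R_\omega$ acts on each piece as the multiplier $\mathcal R_\omega-\mathcal R_\xi$. On each half of the cone we orient $\xi$ so that it is close to $\omega$. This multiplier is then $\theta$ times a cutoff of the same kind, so its norm on $L^\infty$ and on $L^2$ is $O(\theta)$. By invariance,
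\[
2\mathcal T(f_1,f_2,f_3)=\mathcal T(\mathcal R_\omega f_1,\mathcal R_\omega f_2,\mathcal R_\omega f_3)-\mathcal T(-f_1,-f_2,-f_3).
\]
Telescoping the right side gains a factor $\theta$. We sum over $\omega$ by the Cauchy--Schwarz inequality and the almost orthogonality of the pieces of $f_2$ and $f_3$. The result is $O(\theta\int N_2N_3)$.

In the remaining triples, two of the frequencies lie on lines at an angle at least $\theta$. On the set $\xi_1+\xi_2+\xi_3=0$ put $\Phi=\sum\sigma_j|\xi_j|$. By Heron's formula, the product of the four quantities $\big||\xi_1|\pm|\xi_2|\pm|\xi_3|\big|$ equals $4|\xi_i\times\xi_j|^2$ for any $i\ne j$. Hence $\la\lea|\Phi|$.

Let $b(\xi_1,\xi_2)$ be the sum of the products of the cutoffs over these triples, including radial cutoffs. Then $b/\Phi$ is supported in a ball of radius $\lea\la$. Its derivatives of order $j\le7$ are $\lea\la^{-1-j}$. So its inverse Fourier transform has $L^1(\RR^6)$ norm $\lea\la^{-1}$. The trilinear form $\mathcal N$ with this multiplier therefore has norm $\lea\la^{-1}$ on $L^\infty\times L^2\times L^2$. The integrand to be estimated equals $i\frac d{ds}\mathcal N(f_1,f_2,f_3)$, plus three terms in which one $f_j$ is replaced by $(\pr_s+i\sigma_j|D|)f_j$. These three terms are $\lea\la^{-1/2}N_2N_3$. Integrating in $s$ proves the lemma.
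\end{proof}

\subsection{End of the proof of Proposition \ref{Fest}}
Divide $[t_1,t_3]$ into $O(\la^{1/2})$ intervals $I$ of length at most $\la^{-1/2}$. Take a smooth partition $\sum\psi_\alpha(x)^3=1$ at scale $\la^{-1/2}$, and place one factor $\psi=\psi_\alpha$ on each of the three fields in the pairing. On each box pass to the frozen coordinates at a point $(t',x')$ of the box.

By \eqref{high} and \eqref{eg}, the coefficients $g^\flat,n^\flat,\beta^\flat$ and $g,n,\beta$ differ from their frozen values by $\lea\la^{-1/2}$ on the box. So we may freeze the coefficients of $F_0$, and $n_0\,dt$ becomes $ds$. By covariance the integrand is now an $SO(3)$-invariant trilinear form in
\[
(\psi g_\mu,\ \psi\,\pr W_\nu,\ \psi\bar\phi)\qquad\text{or}\qquad(\psi u_\mu,\ \psi W_\nu,\ \psi\bar\phi).
\]
We check that these fields are approximate waves. Derivatives of $\psi$ cost $\la^{1/2}$, which the definition allows. Multiplication by $\psi$ preserves frequency localization up to negligible tails, which we put in $f^0$. Below, the multipliers include a cutoff to a slightly enlarged annulus.

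\emph{The metric.} Set
\[
g^\pm=\tfrac12\Pi(D)\big(\psi g_\mu\mp2i|D|^{-1}\psi k_\mu\big).
\]
On the box the error in Lemma \ref{frozen} is $\lea\la^{1/2}$. Its evolution equations bound $(\pr_s\pm i|D|)g^\pm$. Its divergence and trace equations bound the parts removed by $\Pi(D)$. Up to admissible errors,
\[
\psi g_\mu=g^++g^-,\qquad \psi\,\pr g_\mu=\pr g^++\pr g^-,\qquad \psi k_\mu=\tfrac i2|D|(g^+-g^-).
\]
Thus $\psi g_\mu$ and $\psi u_\mu$ are approximate waves in $L^\infty$, of sizes $\la^\eta/\mu$ and $\la^\eta$.

\emph{The curvature.} Set $W^\pm=\Pi_\pm(D)(\psi W_\nu)$. By \eqref{Wnu} with frozen coefficients, $\psi W_\nu$ is an approximate wave in $L^2$. The boxes have bounded overlap, so its sizes satisfy $\sum_\alpha N_\alpha(t)^2\les(M/\nu)^2$ at each time. The same holds for $\psi\,\pr W_\nu$, with $M$ in place of $M/\nu$.

\emph{The test function.} The derivatives $\pr_tq$ and $\pr_xq$ lie in $\la^{2\eta}S$. Hence $\psi\phi$ equals $q(t',x',D)(\psi\tilde W)$ up to an operator of norm $\lea\la^{-1/2}$ applied to $\tilde W$. Apart from negligible tails, this operator involves only $\tilde W$ on the doubled box. Up to an error of the same size, the frozen multiplier is a bounded scalar multiple of $\Pi_\pm(D)$. So $\psi\phi$ is an approximate wave in $L^2$, with $\sum_\alpha N_\alpha(t)^2\les(M/\la)^2$.

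Apply Lemma \ref{tri} on every box. Sum over $\alpha$ by the Cauchy--Schwarz inequality at each fixed $t$, and then sum over $I$. Each term in the range \eqref{range} contributes at most
\[
C\,(\theta+\la^{1/2}\la^{-3/4})\,\la^{11\eta}(M/\la)^2\les\la^{-2\eta}(M/\la)^2 .
\]
There are $O(\log^2\la)$ such terms, and Proposition \ref{Fest} follows. \qed

\begin{thebibliography}{99}
\bibitem{AIT} A. Ai, M. Ifrim, D. Tataru, \emph{The time-like minimal surface equation in Minkowski space: low regularity solutions}, arXiv:2110.15296.
\bibitem{An1} M. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).
\bibitem{An2} M. Anderson, \emph{Scalar curvature, metric degenerations and the static vacuum Einstein equations on 3-manifolds, I}, Geom. Funct. Anal. 9 (1999).
\bibitem{An3} M. Anderson, \emph{On long-time evolution in general relativity and geometrization of 3-manifolds}, Comm. Math. Phys. 222 (2001).
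\bibitem{Ba} R. Bartnik, \emph{The mass of an asymptotically flat manifold}, Comm. Pure Appl. Math. 39 (1986).
\bibitem{BKM} J. T. Beale, T. Kato, A. Majda, \emph{Remarks on the breakdown of smooth solutions for the 3-D Euler equations}, Comm. Math. Phys. 94 (1984).
\bibitem{CG} R. Catellier, M. Gubinelli, \emph{Averaging along irregular curves and regularisation of ODEs}, Stochastic Process. Appl. 126 (2016).
\bibitem{CFG} F. Chiarenza, E. Fabes, N. Garofalo, \emph{Harnack's inequality for Schr\"odinger operators and the continuity of solutions}, Proc. Amer. Math. Soc. 98 (1986).
\bibitem{CK} D. Christodoulou, S. Klainerman, \emph{The global nonlinear stability of the Minkowski space}, Princeton University Press, 1993.
\bibitem{Co} C. Conley, \emph{Isolated invariant sets and the Morse index}, CBMS 38, 1978.
\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.
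\bibitem{KR} S. Klainerman, I. Rodnianski, \emph{On the breakdown criterion in general relativity}, J. Amer. Math. Soc. 23 (2010).
\bibitem{KR2} S. Klainerman, I. Rodnianski, \emph{Rough solutions of the Einstein-vacuum equations}, Ann. of Math. 161 (2005).
\bibitem{KRS} S. Klainerman, I. Rodnianski, J. Szeftel, \emph{The bounded $L^2$ curvature conjecture}, Invent. Math. 202 (2015).
\bibitem{Par} D. Parlongue, \emph{An integral breakdown criterion for Einstein vacuum equations in the case of asymptotically flat spacetimes}, arXiv:1004.4309.
\bibitem{Pe} P. Petersen, \emph{Riemannian geometry}, 3rd ed., Springer, 2016.
\bibitem{Se} N. \v Se\v sum, \emph{Curvature tensor under the Ricci flow}, Amer. J. Math. 127 (2005).
\bibitem{Shao} A. Shao, \emph{On breakdown criteria for nonvacuum Einstein equations}, arXiv:1008.1605.
\bibitem{Sh} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. 38 (1985).
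\bibitem{W} Q. Wang, \emph{Improved breakdown criterion for Einstein vacuum equations in CMC gauge}, Comm. Pure Appl. Math. 65 (2012).
\end{thebibliography}

\end{document}
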